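\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Compactness under scalar curvature bounds]{Compactness and conjugate points under a lower bound on the scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

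\begin{abstract}
We prove that the compactness theorem of Anderson and Cheeger remains true, in every dimension, when the Ricci curvature is replaced by the scalar curvature. Closed manifolds with scalar curvature and injectivity radius bounded from below and volume bounded from above are precompact in the $W^{1,p}$ and $C^{\alpha}$ topologies. The same technique shows that a complete non-flat manifold with nonnegative scalar curvature has conjugate points, provided its universal covering has at most Euclidean volume growth.
\end{abstract}

\maketitle

\section{Introduction and main results}

The theorem proved by S. B. Myers in 1941, \cite{Mye}, rests on the fact that along a minimizing unit speed geodesic $\gamma$ of an $n$-dimensional Riemannian manifold
\begin{equation}\label{myers}
\int\Ric(\dot\gamma,\dot\gamma)u^2\,dt\leq(n-1)\int (u')^2\,dt
\end{equation}
for every function $u$ vanishing at the endpoints. W. Ambrose, E. Calabi and G. J. Galloway, \cite{Amb,Cal,Gal}, obtained finer compactness criteria by studying the zeros of the associated differential equation. P. Mastrolia, M. Rimoldi and G. Veronelli, \cite{MRV}, extended such criteria to the case $\Ric\geq-(n-1)B^2$, using that the absence of zeros then confines the solution of the Riccati equation between two explicit barriers. A two-sided bound of this type, for the Laplacian of distance functions, is also the starting point of a compactness theorem of a different kind, \cite{AC}.

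\begin{theorem}[Anderson--Cheeger]\label{th_AC}
Given $\kappa,\iota,V>0$, the class of closed Riemannian $n$-manifolds with
\[
\Ric\geq-\kappa,\qquad \inj\geq\iota,\qquad \Vol\leq V
\]
is precompact in the $C^\alpha$ topology for every $\alpha<1$.
\end{theorem}

All these results require information on the Ricci curvature in the direction of each geodesic. It is natural to ask what survives when only its mean over the directions, that is $\Scal/n$, is controlled. The classical answer comes from integrating over the unit tangent bundle, \cite{Hop,Gre}.

\begin{theorem}[Hopf--Green]\label{th_HG}
A closed manifold without conjugate points satisfies $\int_M\Scal\leq0$, with equality only if it is flat.
\end{theorem}

This was extended to complete manifolds by N. Innami and F. F. Guimar\~aes, \cite{Inn,Gui}, under integrability assumptions on the Ricci curvature. For recent estimates of the conjugate radius of open manifolds with uniformly positive scalar curvature we refer to \cite{GZ,Li} and, in dimension three, to \cite{GL,Liu}. As for the structure of manifolds with a lower scalar curvature bound, G. Perelman proved a finiteness theorem assuming that the isoperimetric constant of small balls is almost Euclidean; see \cite[Theorem 37.1]{KL}.

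Our main result says that in Theorem \ref{th_AC} the Ricci curvature can simply be replaced by its trace. No smallness assumption is needed. In what follows manifolds are smooth, connected, without boundary and of dimension $n\geq3$.

\begin{theorem}\label{th_main}
Let $(M_i,g_i)$ be closed Riemannian $n$-manifolds such that
\[
\Scal\geq-\kappa,\qquad \inj\geq\iota,\qquad \Vol\leq V
\]
for some constants $\kappa,\iota,V>0$. Then, up to a subsequence, there are a closed manifold $M$ and diffeomorphisms $F_i:M\to M_i$ such that $F_i^*g_i$ converges to a Riemannian metric strongly in $W^{1,p}$ for every $p<\infty$, hence in $C^\alpha$ for every $\alpha<1$. In particular, the manifolds satisfying these three bounds have finitely many diffeomorphism types.
\end{theorem}

Theorem \ref{th_main} follows from a local estimate for the harmonic radius.

\begin{theorem}\label{th_local}
Given $V>0$, $Q>1$ and $n<p<\infty$, there is $r_0=r_0(n,V,Q,p)>0$ with the following property. Let $M$ be complete, and suppose that $\Scal\geq-1$ and $\inj\geq1$ at all points of a ball $B(x,1)$ of volume at most $V$. Then there are harmonic coordinates on $B(x,r_0)$ in which
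\[
Q^{-1}\delta\leq g\leq Q\delta,\qquad r_0^{1-n/p}\|\partial g\|_{L^p}\leq Q-1.
\]
\end{theorem}

The scale invariant counterpart of this estimate is a non-compact version of Theorem \ref{th_HG}, with no assumption on the Ricci tensor.

\begin{theorem}\label{th_rigid}
Let $M$ be a complete manifold with $\Scal\geq0$, and suppose that the balls of its universal covering satisfy
\begin{equation}\label{growth}
\liminf_{R\to\infty}\frac{\Vol B(o,R)}{R^n}<+\infty .
\end{equation}
Then either $M$ is flat or some geodesic of $M$ contains a pair of conjugate points.
\end{theorem}

\begin{remark}
{\rm A lower Ricci bound controls both the scalar curvature and the volume of balls, so Theorem \ref{th_local} contains the harmonic radius estimate of \cite{AC}. Our proofs use the volume assumptions of Theorems \ref{th_local} and \ref{th_rigid} in an essential way, and we do not settle whether they can be removed. In Theorem \ref{th_main}, as in Theorem \ref{th_AC}, the volume bound is clearly necessary.}
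\end{remark}

\begin{remark}
{\rm For $n\neq4$, finiteness of diffeomorphism types follows from the bounds on $\inj$ and $\Vol$ alone, by \cite{Cro80,GPW} and the Poincar\'e conjecture. That method gives neither convergence of the metric tensors nor smooth finiteness in dimension four.}
\end{remark}

\begin{remark}
{\rm Other rigidity theorems for open manifolds without conjugate points concern universal coverings of closed manifolds, \cite{Cro92}, surfaces, \cite{BE}, and asymptotically Euclidean metrics, \cite{GMT}. In Theorem \ref{th_rigid} nothing is assumed on the geometry at infinity besides \eqref{growth}.}
\end{remark}

Under our assumptions the Riccati equation along a single geodesic has no barriers, and the splitting theorem, on which the proof of Theorem \ref{th_AC} relies, is not available. We replace them in three steps. In Section 2 we show that, below the injectivity radius, a weighted volume ratio is almost increasing and detects cones. In Section 3 we prove that a H\"older bound on the metric improves to compactness in $W^{1,p}$. The reason is that the absence of conjugate points bounds a family of first order singular integrals of the metric from below, while the scalar curvature bounds their sum from above. In Section 4 we consider a singular limit cone of least density. A topological argument shows that its singular set has codimension at least three, and then \eqref{myers} forces it to be Ricci-flat, which contradicts Bishop's inequality. The general scheme of blow-up and cone splitting is borrowed from \cite{And,CC}.

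\section{A monotonicity formula for the volume of balls}

We set $m=n-1$ and denote by $\B_r\subset\R^n$ the Euclidean ball of radius $r$, with $\omega_n=|\B_1|$. On the unit tangent bundle $SM$, let $\phi_t$ be the geodesic flow, $X$ its generator and $\mu$ the Liouville measure, normalized so that the fibers have mass one.

Suppose $\inj>2R$ on the closure of $B=B(o,R)$. Then every geodesic segment in $B$ has length at most $2R$ and is minimizing. We call the maximal ones \emph{chords}. By the invariance of $\mu$, the integral of a function over $SB$ is unchanged if the function is replaced by its mean along each chord. Hence an inequality between integrals which holds along almost every chord also holds for the integrals over $SB$. This is the form of Santal\'o's formula that we need; compare \cite{Cro80}. For instance, \eqref{myers} gives
\begin{equation}\label{index}
\mathcal Q(\varphi):=\int\left[m(X\varphi)^2-\Ric(v,v)\varphi^2\right]d\mu\geq0,\qquad \varphi\in C_c^\infty(SB).
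\end{equation}

Let $r=d(o,\cdot)$. Along a chord, let $p_0$ be the minimum of $r$, let $t_0$ be the first time it is attained, and let $\sigma=\operatorname{sign}(t-t_0)$. We regard $p_0$ and $\sigma$ as functions on $SB$. For $P>0$ put $\psi=\sqrt{(r^2-P^2)_+}$ and define
\[
D_P=\begin{cases}
0&\text{if }r\leq P,\\
\max\{|X\psi|,1\}-\sigma X\psi&\text{if }p_0\leq P<r,\\
(|X\psi|-1)_+&\text{if }P<p_0.
\end{cases}
\]
Note that $D_P\geq0$.

\begin{lemma}\label{lem_mono}
There is a continuous, positive, non-increasing function $K$ on $[0,\infty)$, depending only on $n$, which is constant on $[0,1]$ and satisfies $K(s)\leq C(1+s)^{-n-1}$ and $\int_{\R^n}K(|x|)dx=1$, such that
\[
\Theta_R(o,P):=P^{-n}\int_{B(o,R)}K(r/P)
\]
obeys, for a.e. $P\leq R/2$,
\begin{equation}\label{mono}
\frac{d}{dP}\Theta_R(o,P)\geq \frac{c}{P^{n+1}}\int_{SB}D_P\,d\mu-\frac{C}{R}\Theta_R(o,P).
\end{equation}
Here $c,C>0$ depend only on $n$. In particular $e^{CP/R}\Theta_R(o,P)$ is non-decreasing and at least $1$, and
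\begin{equation}\label{upper}
P^{-n}\Vol B(o,P)\leq CR^{-n}\Vol B(o,R),\qquad 0<P\leq R.
\end{equation}
\end{lemma}

\begin{proof}
Let $c_P=(|X\psi|-1)_+$ where $r>P$, and $c_P=-1$ where $r\leq P$. The mean of $c_P$ over a fiber is $k(r/P)$, where $k=-1$ on $[0,1]$ and, for $s>1$, $k(s)$ is the mean over $v\in\Sp^{m}$ of $(s|v_1|/\sqrt{s^2-1}-1)_+$. Thus $k$ is locally integrable, positive on $(1,\infty)$ and $O(s^{-n-1})$ at infinity. In particular $\psi$ is absolutely continuous along almost every chord.

On a chord with $p_0>P$ we have $c_P=D_P$. On a chord with $p_0\leq P$ we have $c_P=D_P+\sigma X\psi-1$ a.e. Since its length $\ell$ is at most $2R$,
\[
\int c_P\,dt=\int D_P\,dt+2\sqrt{R^2-P^2}-\ell\geq\int D_P\,dt-\frac{2P^2}{R}.
\]
Such a chord spends time at least $2P$ in $B(o,2P)$. Integrating over the chords we get
\begin{equation}\label{chords}
\int_Bk(r/P)\geq\int_{SB}D_P\,d\mu-\frac PR\Vol B(o,2P).
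\end{equation}

Along the straight lines of $\R^n$ one has $D_P=0$ and $\int c_P\,dt=0$. Therefore $\int_0^\infty k(s)s^{m}ds=0$. Define
\[
K(s)=c\,s^{-n}\int_s^\infty k(t)t^{m}dt,
\]
where $c>0$ is fixed by the normalization. Then $-(nK+sK')=ck$, and $K$ has the stated properties. Moreover $P\,d\Theta_R/dP=cP^{-n}\int_Bk(r/P)$ and $P^{-n}\Vol B(o,2P)\leq\Theta_R/K(2)$. So \eqref{chords} gives \eqref{mono}. The last assertions follow, since $\Theta_R(o,0^+)=1$.
\end{proof}

Fix $\Lambda>0$. We say that a sequence of complete pointed $n$-manifolds $(M_i,x_i)$ is \emph{admissible} if there are $R_i\to\infty$ such that, for all $y\in B(x_i,R_i)$,
\[
\Scal(y)\geq-1/R_i,\qquad\inj(y)\geq R_i,\qquad \Vol B(y,t)\leq\Lambda t^n\quad\text{for }t\leq R_i.
\]
We write $\Theta_i=\Theta_{R_i/4}$. The region $\{r>\lambda P\}$ contributes at most $C\Lambda/\lambda$ to $\Theta_i(y,P)$. Hence Lemma \ref{lem_mono} also yields $\Vol B(y,t)\geq c(n,\Lambda)t^n$ on bounded sets. A subsequence therefore converges, in the pointed measured Gromov--Hausdorff sense, to a proper geodesic space $(Z,d,\vv,x)$ whose balls of radius $t$ have measure comparable to $t^n$. The functions $\Theta_i$ converge to
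\[
\Theta(y,P)=P^{-n}\int_ZK(d(y,\cdot)/P)\,d\vv\geq1,
\]
which is non-decreasing in $P$. Its limit $\Theta(Z)$ as $P\to\infty$ is finite. It does not depend on $y$, because $P^n\Theta(y',P)\leq(P+d)^n\Theta(y,P+d)$ for $d=d(y,y')$. We call $o\in Z$ a \emph{vertex} if $\Theta(o,\cdot)$ is constant.

Given $o\in Z$ we choose $o_i\to o$ and set $\rho=d(o,\cdot)^2/2$ and $\rho_i=d(o_i,\cdot)^2/2$. Convergence in measure will always mean convergence in measure over $B(x_i,L)$ for every fixed $L$.

\begin{lemma}\label{lem_vertex}
Let $o$ be a vertex. Then, for every $T$,
\begin{equation}\label{flow}
(X\rho_i)\circ\phi_T-X\rho_i-T\to0\quad\text{in measure}.
\end{equation}
Moreover, if $\Phi_i$ are Lipschitz functions on $SM_i$, supported over $B(x_i,L)$, with $\Phi_i$ and $X\Phi_i$ bounded in $L^2$, then
\begin{equation}\label{weak}
\int(X\Phi_i\,X\rho_i+\Phi_i)\,d\mu\to0.
\end{equation}
\end{lemma}

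\begin{proof}
By \eqref{mono}, $\int_a^b\int D_P\,d\mu\,dP\to0$ for all $0<a<b$. Hence
\[
F:=\int_0^r\min\{D_P,1\}\,dP\to0\quad\text{in measure}.
\]
Now $F$ is a fixed continuous function of $(r,Xr,p_0,\sigma)$. Put $p=r\sqrt{1-(Xr)^2}$, so that $(X\psi)^2-1=(P^2-p^2)/\psi^2$ for $P<r$. Then $D_P>0$ for $P$ strictly between $p$ and $p_0$, and also for $P\in(p_0,r)$ if $\sigma Xr<0$. So $F$ vanishes only where $rXr$ equals $\xi:=\sigma\sqrt{r^2-p_0^2}$. By compactness, $X\rho_i-\xi\to0$ in measure.

For $\eps>0$ the function $\xi_\eps=\sigma(|\xi|-\eps)_+$ is Lipschitz along chords, with derivative $X\rho_i/\xi$ where $|\xi|>\eps$. Thus
\[
|X\xi_\eps-1|\leq\eps^{-1}|X\rho_i-\xi|+\mathbf 1_{\{|\xi|\leq\eps\}}.
\]
Over a fixed ball, the measure of $\{|\xi|\leq\eps\}$ is at most that of $\{|rXr|\leq2\eps\}$ plus $o(1)$. The latter measure is $O(\eps)$ uniformly in $i$, since on each fiber $Xr$ is a linear function of norm one. Integrating along the flow, and letting $i\to\infty$ and then $\eps\to0$, we obtain \eqref{flow}.

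The functions in \eqref{flow} are locally uniformly bounded, so they tend to zero in $L^2_{loc}$. Then \eqref{weak} follows from $\int X\Phi_i\,d\mu=0$ and the identity
\[
\int\Phi_i\left[(X\rho_i)\circ\phi_1-X\rho_i\right]d\mu=-\int_0^1\int X\Phi_i\,(X\rho_i)\circ\phi_s\,d\mu\,ds.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem_two}
Let $o,o'$ be vertices at distance $d$, with associated functions $\rho,\rho'$. Then
\begin{itemize}
\item[i)] $|\nabla\rho_i-\nabla\rho'_i|\to d$ in measure;
\item[ii)] for $t\in[0,1]$, the function $f=(1-t)\rho+t\rho'-t(1-t)d^2/2$ is nonnegative and $\vv\{f\leq s^2/2\}=\Theta(Z)\,\omega_ns^n$ for all $s>0$.
\end{itemize}
\end{lemma}

\begin{proof}
For uniformly Lipschitz functions $u_i$ on $M_i$ with uniformly bounded support, \eqref{weak} reads
\begin{equation}\label{lap}
\int\left(\langle\nabla u_i,\nabla\rho_i\rangle+nu_i\right)\to0,
\end{equation}
and similarly for $\rho_i'$. Let $z_i=\rho_i'-\rho_i$, $z=\rho'-\rho$ and $\chi\in C_c^\infty([0,\infty))$. Subtracting the two identities, with $u_i=\int_{\rho_i}^\infty\chi$, we get $\int\chi(\rho_i)\langle\nabla\rho_i,\nabla z_i\rangle\to0$. The choices $u_i=\chi(\rho_i)$ and $u_i=\chi(\rho_i)z_i$ in \eqref{lap} then give
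\[
\int_Z\left(n\chi(\rho)+2\rho\chi'(\rho)\right)u\,d\vv=0\qquad\text{for }u=1\text{ and }u=z.
\]
Since $\chi$ is arbitrary, $s^{-n}\int\chi(\rho/s^2)u\,d\vv$ is independent of $s$. For $u=1$ this shows that $\vv(B(o,s))=\Theta(Z)\omega_ns^n$. For $u=z$, letting $s\to0$, it shows that $\int\chi(\rho)(2z-d^2)\,d\vv=0$. As $|\nabla z_i|^2=2z_i-2\langle\nabla\rho_i,\nabla z_i\rangle$, we conclude that
\begin{equation}\label{mean}
\int\chi(\rho_i)\left(|\nabla z_i|^2-d^2\right)\to0.
\end{equation}
On the other hand $z_i\circ\phi_T-z_i-TXz_i\to0$ in measure by \eqref{flow}, while $|z|\leq d\,d(o,\cdot)+d^2/2$. Taking $T$ large we see that $(|Xz_i|-d)_+\to0$ in measure, and hence so does $(|\nabla z_i|-d)_+$. Together with \eqref{mean} this proves i).

The triangle inequality gives $f\geq0$. The corresponding functions $f_i$ satisfy \eqref{lap}, and by i)
\[
|\nabla f_i|^2-2f_i=t(1-t)\left(d(o_i,o_i')^2-|\nabla z_i|^2\right)\to0\quad\text{in measure}.
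\]
As above, $s^{-n}\vv\{f\leq s^2/2\}$ is constant. Letting $s\to\infty$ gives its value.
\end{proof}

\section{Estimates in harmonic coordinates}

We define the \emph{harmonic radius} $r_H(x)$ as the supremum of those $r$ for which there is a harmonic chart from a neighborhood of $x$ onto $\B_r$, sending $x$ to $0$, in which
\begin{equation}\label{chart}
\sup|g-\delta|+r^{3/4}[g]_{C^{3/4}}\leq1/10.
\end{equation}
Restricting charts to smaller balls, one sees that $r_H$ is either identically $+\infty$ or positive and $2$-Lipschitz. This section is devoted to the following result.

\begin{proposition}\label{prop_reg}
Consider all the metrics $g$ on $\B_1$ which come from a harmonic chart of a complete manifold, satisfy \eqref{chart} with $r=1$, and have $\Scal\geq-1$ and $\inj\geq1$ at the points of the chart. For every $p<\infty$ these metrics are
\begin{itemize}
\item[i)] bounded in $W^{1,p}(\B_{3/4})$;
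\item[ii)] precompact in $W^{1,p}(\B_{1/2})$.
\end{itemize}
\end{proposition}

We may pass to small balls, rescale, and make a linear change of coordinates. So we assume that the harmonic chart is defined on $\B_4$, where
\begin{equation}\label{norm}
\|g-\delta\|_{C^{3/4}}\leq\eta,\qquad\Scal\geq-1,\qquad\inj\geq10,
\end{equation}
with $\eta$ as small as we wish, and we prove the estimates in the interior of $\B_1$. Let $H=\zeta(g-\delta)$, where $\zeta\in C_c^\infty(\B_4)$ is a cut-off function equal to $1$ on $\B_3$.

Fix $o\in\B_2$. In the next three lemmas we use the coordinates $y=g(o)^{1/2}(x-o)$, which are still harmonic, and we denote by $h$ the tensor $H-H(o)$ written in these coordinates. Thus $h$ is bounded, $h=g-\delta$ on $\B_{1/2}$, and $|h(y)|\leq C\eta|y|^{3/4}$. We write $y=t\omega$ with $\omega\in\Sp^m$, and set
\[
\beta(t\omega)=\frac12\int_0^th(s\omega)(\omega,\omega)\,ds.
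\]
Unless otherwise stated, constants depend only on $n$. The first lemma is a form of the regularity of geodesics of H\"older metrics due to A. Lytchak and A. Yaman, \cite{LY}; we include the short proof.

\begin{lemma}\label{lem_geo}
Let $r=d(o,\cdot)$ and $\gamma_v(t)=\exp_o(tv)$, $|v|=1$. For $t\leq1/4$,
\[
r(t\omega)=t+\beta(t\omega)+O(t^{11/5}),\qquad|\dot\gamma_v(t)-v|\leq Ct^{3/5}.
\]
\end{lemma}

\begin{proof}
Let $\gamma:[0,t]\to\R^n$ be the minimizing geodesic from $0$ to $t\omega$, with constant speed. Let $c(s)=s\omega$ and $a^2=t^{-1}\int|\dot\gamma-\omega|^2$. Then $a\leq C$ and $|\gamma-c|\leq ta$. Denoting by $E$ the mean squared $g$-speed of a curve, we have
\[
0\geq E(\gamma)-E(c)=a^2+O\big((ta)^{3/4}+t^{3/4}a\big).
\]
Hence $a\leq Ct^{3/5}$ and $E(\gamma)=E(c)+O(t^{6/5})$. This is the first estimate, because $r=t\sqrt{E(\gamma)}$ and $E(c)=1+2\beta/t$. The same argument applies to every subarc of $\gamma_v$. So the mean oscillation of $\dot\gamma_v$ on intervals of length $\ell$ is $O(\ell^{3/5})$, and Campanato's criterion gives the second estimate.
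\end{proof}

The scalar curvature enters through a lower bound for its linear part. Here $\Delta$ is the Euclidean Laplacian.

\begin{lemma}\label{lem_scal}
For every $\varphi\in C_c^\infty(\B_{1/2})$ and $f=\varphi^2$,
\[
\int\langle h,\partial^2f-(\Delta f)\delta\rangle\,dy\geq-C\int\left[f+|h|^2\left(|\partial^2f|+|\partial\varphi|^2\right)\right]dy.
\]
\end{lemma}

\begin{proof}
Let $\tau=\log\det g$ and $q=g^{ij}\Gamma^k_{il}\Gamma^l_{jk}$. In harmonic coordinates one has $\Delta_g=g^{ij}\partial_i\partial_j$ and $\Scal=q-\frac12\Delta_g\tau$. Therefore
\[
\Delta_ge^{-\tau}=e^{-\tau}\left(|\nabla\tau|^2-2q+2\Scal\right).
\]
Furthermore
\[
-2q=\tfrac12|\partial h|^2-\partial_lh_{ik}\partial_kh_{il}+O(\eta|\partial h|^2),\qquad
\partial_kh_{ik}=\tfrac12\partial_i\tau+O(\eta|\partial h|).
\]
Two integrations by parts give
\[
\int f\,\partial_lh_{ik}\partial_kh_{il}=\int f\,\partial_kh_{ik}\partial_lh_{il}+O\Big(\int|\varphi||\partial\varphi||h||\partial h|\Big).
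\]
For small $\eta$ the errors are absorbed by $\frac12f|\partial h|^2$, and we find
\[
\int(e^{-\tau}-1)\Delta_gf\,d\!\Vol=\int f\Delta_ge^{-\tau}d\!\Vol\geq-C\int\left(f+|h|^2|\partial\varphi|^2\right).
\]
Up to errors $O(\int|h|^2|\partial^2f|)$, the left hand side equals $-\int\tr h\,\Delta f$, and the identity $\int\Delta_gf\,d\!\Vol=0$ says that $\int\langle h,\partial^2f\rangle=\frac12\int\tr h\,\Delta f$. The lemma follows.
\end{proof}

For a smooth even function $w$ on $\Sp^m$ define
\[
T_w=\mathrm{p.v.}\int_{\R^n}\frac{\langle h(y),E_w(\omega)\rangle}{|y|^{n+1}}dy,\qquad
E_w=\frac w2\,\delta+\frac{\Delta_{\Sp}w-(n+1)w}{4}\,\omega\otimes\omega+\omega\otimes\nabla_{\Sp}w.
\]
This is an operator of order one in $h$. The next lemma bounds it in terms of the H\"older norm \eqref{norm} alone, and is our substitute for the Riccati barriers.

\begin{lemma}\label{lem_T}
For all indices $j,l$ we have $|T_{\omega_j\omega_l}|\leq C$.
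\end{lemma}

\begin{proof}
By linearity it suffices to prove that $T_1\leq C$ and that $T_w\geq-C$ for $w=1\pm\frac12\omega_j\omega_l$. Let $R\leq1/8$ be a small dimensional constant. Let $\chi$ be smooth and non-increasing, equal to $1$ on $[0,R/2]$ and to $0$ on $[R,\infty)$. Put $\chi_s(t)=\chi(t)(1-\chi(t/s))$ for small $s>0$.

\emph{Upper bound.} Apply Lemma \ref{lem_scal} to $\varphi=|y|^{-m/2}\chi_s(|y|)$. The right hand side is bounded uniformly in $s$, since $|h|^2|y|^{-n-1}\leq C|y|^{1/2-n}$. For $f=|y|^{-m}$ we have $\partial^2f-(\Delta f)\delta=-4mE_1|y|^{-n-1}$. The contribution of the region $|y|\leq s$ to the left hand side tends to zero, because $h$ is smooth, $h(0)=0$, and the linear part of $h$ is odd. Letting $s\to0$ we get $T_1\leq C$.

\emph{An inequality for the Jacobian.} In a parallel frame of $\dot\gamma_v^\perp$, let $A$ and $A_1$ be the matrix solutions of the Jacobi equation with $A(0)=A_1'(0)=0$ and $A'(0)=A_1(0)=I$. Then $N=A^{-1}A_1$ satisfies $N'=-A^{-1}(A^{-1})^T$ and $N=t^{-1}I+O(t)$. The broken Jacobi field which equals $e$ at $0$ and vanishes at $\pm\ell$ has index $\langle(N(\ell)-N(-\ell))e,e\rangle$. This is nonnegative for $\ell\leq R$. Set $J(v,t)=t^{-m}\det A(t)$. Taking traces and using $|A^{-1}|^2\geq mt^{-2}J^{-2/m}$, as in the Berger--Kazdan argument, \cite{Bes}, we obtain
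\[
\int_0^\ell\left(J(v,t)^{-2/m}+J(-v,t)^{-2/m}-2\right)\frac{dt}{t^2}\leq\frac2\ell.
\]
The function $\Psi(J)=\frac m2(J^{-2/m}-1)+J-1$ satisfies $\Psi(J)\geq c\min\{|J-1|,|J-1|^2\}$. Multiply the last display by $-\chi'(\ell)w(v)$ and integrate. Since $w$ is even and $w\geq1/2$, we get
\begin{equation}\label{jac}
\tfrac12\mathcal E\leq I_w+C,
\end{equation}
where
\[
\mathcal E=\iint\frac{\chi}{t^2}\Psi(J)\,dt\,dv,\qquad I_w=\iint\frac{\chi}{t^2}w(v)(J-1)\,dt\,dv.
\]
Both integrals are finite because $g$ is smooth. We are going to show that
\begin{equation}\label{linear}
|I_w-T_w|\leq\tfrac14\mathcal E+C.
\end{equation}
Together with \eqref{jac}, this gives $T_w\geq-C$.

\emph{Proof of \eqref{linear}.} Let $a(t)=\chi_s(t)t^{-2}$ and $b(t)=\int_t^\infty a\leq\chi(t)/t$. Let $W(y)=w(y/|y|)$. Inside integrals in $dt\,dv$ we evaluate $W$ at $\gamma_v(t)$ and write $W'$ for its derivative in $t$. By Lemma \ref{lem_geo}, $|W-w(v)|+t|W'|\leq Ct^{3/5}$. Since $\int a(W-w)dt=\int bW'dt$, we have
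\begin{equation}\label{split}
\iint aw(J-1)=\iint a(WJ-w)-\iint bW'J+\iint\left[bW'-a(W-w)\right](J-1).
\end{equation}
If $R$ is small, then $Ct^{3/5}|J-1|\leq\frac14\Psi(J)+C't^{6/5}$ for $t\leq R$. So the last term is at most $\frac14\mathcal E+C$ in absolute value.

The other two terms can be written using $d\!\Vol=t^mJ\,dt\,dv$. We expand them in the coordinates $y=t\omega$ by means of Lemma \ref{lem_geo}, which also gives $\partial r=\omega+O(t^{3/5})$. All the errors in the integrands below are $O(t^{-m-4/5})$ uniformly in $s$, and hence contribute $O(1)$. First,
\begin{align*}
\iint a(WJ-w)&=\int\left[a(r)r^{-m}\sqrt{\det g}-a(t)t^{-m}\right]W\,dy\\
&=\int\left[\tfrac12at^{-m}\tr h+(at^{-m})'\beta\right]W\,dy+O(1).
\end{align*}
Next, let $F'=bt^{-m}$. We use $\omega\cdot\partial W=0$ and $g^{ij}\sqrt{\det g}=(1+\frac12\tr h)\delta_{ij}-h_{ij}+O(t^{3/2})$, and integrate by parts:
\begin{align*}
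\iint bW'J&=\int g^{ij}\sqrt{\det g}\;\partial_i(F(r))\,\partial_jW\,dy\\
&=-\int(F(r)-F(t))\Delta W\,dy-\int F'(t)\,h(\omega,\partial W)\,dy+O(1)\\
&=-\int F'(t)\left[\beta\Delta W+h(\omega,\partial W)\right]dy+O(1).
\end{align*}
There is no boundary term at the origin, since $b$ is bounded for fixed $s$. Hence, up to $O(1)$, the first two terms on the right of \eqref{split} add up to
\[
\iint\left[\frac a2w\tr h+\Big(a'-\frac{ma}{t}\Big)\beta w+\frac b{t^2}\beta\Delta_{\Sp}w+\frac bt\,h(\omega,\nabla_{\Sp}w)\right]d\omega\,dt.
\]
The linear part of $h$ at $0$ disappears after integration in $\omega$, so we may let $s\to0$ by dominated convergence. Replacing then $a,b$ by $t^{-2},t^{-1}$ changes the integral by $O(1)$. An integration by parts in $t$ replaces $t^{-3}\beta$ by $\frac14t^{-2}h(\omega,\omega)$, and what we obtain is exactly $T_w$.
\end{proof}

\begin{proof}[Proof (of Proposition \ref{prop_reg}, i)]
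We first compute the symbol of $T_w$. Let $h(y)=(e^{i\xi\cdot y}-1)\hat h$, with $\hat h$ a constant symmetric matrix, and put $q(\omega)=\hat h(\omega,\omega)$. Radial integration gives
\[
T_w=-\frac\pi2\int_{\Sp^m}|\omega\cdot\xi|\,\langle\hat h,E_w\rangle=-\frac\pi2\int_{\Sp^m}w\,\mathcal D(|\omega\cdot\xi|),
\]
where
\[
\mathcal D(\ell)=\tfrac12\ell\tr\hat h+\tfrac14(\Delta_{\Sp}-n-1)(\ell q)-\dv_{\Sp}\big(\ell\,(\hat h\omega)^\top\big).
\]
For $\ell=\omega\cdot\xi$ we have
\begin{align*}
\Delta_{\Sp}(\ell q)&=2\ell\tr\hat h+4\hat h(\omega,\xi)-3(n+1)\ell q,\\
\dv_{\Sp}\big(\ell\,(\hat h\omega)^\top\big)&=\ell\tr\hat h+\hat h(\omega,\xi)-(n+1)\ell q,
\end{align*}
so that $\mathcal D(\ell)=0$. Thus $\mathcal D(|\ell|)$ comes only from the jump of the normal derivative of $|\ell|q$ across the equator, and
\begin{equation}\label{symbol}
T_w=-\frac\pi4|\xi|\int_{\Sp^m\cap\,\xi^\perp}w(\omega)\,\hat h(\omega,\omega).
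\end{equation}

We return to the coordinates $x$. For a constant metric $G$ near $\delta$ and a symmetric tensor $u$, let $\mathcal T_Gu(x)$ be the following list of numbers: the integrals $T_{\omega_j\omega_l}$ of the tensor $u(x+\cdot)-u(x)$, after the linear change of coordinates $G^{1/2}$, and the quantities $G^{ij}(\partial_iu_{jk}-\frac12\partial_ku_{ij})(x)$. Then $\mathcal T_G$ is a Fourier multiplier whose symbol is homogeneous of degree one and smooth in $G$ and $\xi\neq0$.

The symbol of $\mathcal T_\delta$ is injective. Indeed, if \eqref{symbol} vanishes for all quadratic $w$, then $\hat h=0$ on $\xi^\perp\times\xi^\perp$, and the remaining equation $\hat h\xi=\frac12(\tr\hat h)\xi$ forces $\hat h=0$. By Mikhlin's multiplier theorem, $\|\partial u\|_{L^p}\leq C_p\|\mathcal T_\delta u\|_{L^p}$ for $1<p<\infty$. Mikhlin's theorem for the derivatives of $\mathcal T_G$ in $G$, and the Sobolev embedding in the variable $G$, also give
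\[
\Big\|\sup_{|G-\delta|\leq\eta}|\mathcal T_Gu-\mathcal T_\delta u|\Big\|_{L^p}\leq C_p\eta\|\partial u\|_{L^p}.
\]

Lemma \ref{lem_T} and the harmonicity of the coordinates say that $|\mathcal T_{g(x)}H(x)|\leq C$ on $\B_2$. Take $u=\zeta_1H$, where $\zeta_1\in C_c^\infty(\B_2)$ equals $1$ on $\B_1$. The integral components of $\mathcal T_Gu-\zeta_1\mathcal T_GH$ at $x$ are principal value integrals of $(\zeta_1(x+y)-\zeta_1(x))H(x+y)$ against even kernels of degree $-n-1$. Since $H$ is bounded in $C^{3/4}$, they are $O((1+|x|)^{-n-1})$. The same is clear for the differential components. So the function $x\mapsto\mathcal T_{\delta+H(x)}u(x)$ is bounded in $L^p(\R^n)$, and
\[
\|\partial u\|_{L^p}\leq C_p+C_p\eta\|\partial u\|_{L^p}.
\]
We conclude by choosing $\eta=\eta(n,p)$ small.
\end{proof}

To get strong convergence we test \eqref{index} on directions almost tangent to the wave fronts of a possible oscillation.

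\begin{proof}[Proof (of Proposition \ref{prop_reg}, ii)]
By i), it is enough to consider metrics $g_i$ satisfying \eqref{norm} and converging to $g$ uniformly and weakly in all the spaces $W^{1,p}(\B_4)$, and to prove strong convergence in $W^{1,2}_{loc}(\B_1)$. Let $u_i=\zeta_1(g_i-g)$.

We use the H-measure of the sequence $|D|u_i$, see \cite{Tar,Ger}. Up to a subsequence, there are a measure $\nu\geq0$ on $\R^n\times\Sp^m$ and a field $N(x,\xi)$ of nonnegative symmetric bilinear forms of trace one, on the space of symmetric matrices, such that
\begin{equation}\label{Hmeas}
\int c\;\partial_j\langle B(D),u_i\rangle\,\partial_l\langle B'(D),u_i\rangle\,dx\to\int c\,\xi_j\xi_l\,N(B(\xi),B'(\xi))\,d\nu.
\end{equation}
Here $c\in C_c(\R^n)$, and $B,B'$ are real, even, smooth matrix symbols, homogeneous of degree zero. We have to show that $\nu=0$ over $\B_1$.

Parametrize the unit vectors of $g_i$ as $e_i=g_i^{-1/2}\omega$, and set $e=g^{-1/2}\omega$. Then $X$ is $e_i\cdot\partial_x$ plus a vector field on $\Sp^m$ of size $O(|\partial g_i|)$. In harmonic coordinates $\Ric=-\frac12g_i^{jl}\partial_j\partial_lg_i+O(|\partial g_i|^2)$, so for compactly supported $\varphi$
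\begin{equation}\label{ricweak}
\int\Ric(v,v)\varphi\,d\mu=\frac12\int g_i^{jl}(\partial_jg_i)(e_i,e_i)\,\partial_l\varphi\,d\mu+O\Big(\int|\partial g_i|^2|\varphi|\,d\mu\Big).
\end{equation}
Let $B(x,\xi,\omega)$ be a finite sum of terms $b(x)w(\omega)B_0(\xi)$, with $b\in C_c^\infty(\B_1)$, $w$ smooth and $B_0$ as above. Set $f_i=\langle B(x,D,\omega),u_i\rangle$. These functions tend to zero weakly in every $W^{1,p}$, and uniformly together with their derivatives in $\omega$.

Fix $\varphi_0\in C_c^\infty(\B_2)$ equal to $1$ on $\B_1$, and apply \eqref{index} to $\varphi_0+f_i$. We have $X\varphi_0\,Xf_i=0$. By \eqref{ricweak}, $\mathcal Q(\varphi_0)$ is bounded by a constant $C_0$ independent of $B$, and $\int\Ric(v,v)f_i^2d\mu\to0$. Passing to the limit with \eqref{Hmeas} we find
\[
\iint\left[|\xi|_g^2\,N(e\otimes e,B)-m(\xi\cdot e)^2N(B,B)\right]\sqrt{\det g}\;d\omega\,d\nu\leq C_0,
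\]
where $d\omega$ has mass one. By density this holds for all continuous $B$ which are even in $\xi$ and compactly supported over $\B_1$. Choose
\[
B=\lambda\,b(x)\,\eps^{-1}\theta(\xi\cdot e/\eps)\,e\otimes e,
\]
where $b\geq0$ and $\theta\geq0$ is an even bump function. The quadratic term is $O(\lambda^2\eps)$. Letting $\eps\to0$ and then $\lambda\to+\infty$, we see that, for $\nu$-a.e. $(x,\xi)$ over $\B_1$, the kernel of $N$ contains $e\otimes e$ whenever $\xi\cdot e=0$.

Moreover $g^{jl}(\partial_j(u_i)_{lk}-\frac12\partial_k(u_i)_{jl})\to0$ strongly in $L^2(\B_1)$, since the coordinates are harmonic for $g_i$ and for $g$. By \eqref{Hmeas}, the kernel of $N$ also contains the functionals $\hat h\mapsto g^{jl}(\xi_j\hat h_{lk}-\frac12\xi_k\hat h_{jl})$. As in the proof of i), no nonzero $\hat h$ is annihilated by both families, so together they span the whole space. Since $N$ has trace one, this forces $\nu=0$ over $\B_1$.
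\end{proof}

\section{Compactness and rigidity results}

The three main theorems will follow from the next statement.

\begin{proposition}\label{prop_main}
Every admissible sequence satisfies $r_H(x_i)\to\infty$.
\end{proposition}

We argue by contradiction. From now on a \emph{limit space} is the limit $Z$ of an admissible sequence for which $r_H(x_i)$ is bounded, and we suppose that limit spaces exist. Constants may now depend on $\Lambda$.

We can assume that the harmonic radii converge to a $2$-Lipschitz function $r_H$ on $Z$. We set $S=\{r_H=0\}$ and $\Reg=Z\setminus S$. By Proposition \ref{prop_reg} and the usual patching of harmonic charts (see \cite{AC} and \cite[Chapter 11]{Pet}), $\Reg$ is a manifold with a metric $g\in W^{1,p}_{loc}$, and on $\Reg$ the measure $\vv$ is the Riemannian one. Each relatively compact open subset of $\Reg$ embeds in $M_i$, compatibly with the Gromov--Hausdorff convergence, so that the metrics converge to $g$ strongly in $W^{1,p}$ for all $p<\infty$.

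Hence the Ricci tensors converge, as distributions, to the Ricci tensor of $g$. As test functions we can use compactly supported functions which belong to all the spaces $W^{1,p}$. In this sense
\begin{equation}\label{limitineq}
\Scal\geq0\ \text{ on }\Reg,\qquad\mathcal Q\geq0\ \text{ on test functions on }S\Reg.
\end{equation}
If $\Ric=0$, then $g$ is smooth by elliptic regularity.

Let $o$ be a vertex. Passing to the limit in \eqref{weak} gives $X^2\rho=1$ weakly, that is
\begin{equation}\label{hess}
\Hess\rho=g\quad\text{on }\Reg.
\end{equation}
In particular $\rho\in W^{2,p}_{loc}(\Reg)$ and $|\nabla\rho|^2=2\rho$. Since $|\nabla\rho_i|^2=2\rho_i$, the weak convergence $\nabla\rho_i\to\nabla\rho$ is strong in $L^2_{loc}(\Reg)$.

\begin{lemma}\label{lem_flat}
There is a constant $C_0$ such that every limit space with $\Ric=0$ on $\Reg$ satisfies $S\neq\emptyset$ and $\dist(\cdot,S)\leq C_0r_H$.
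\end{lemma}

\begin{proof}
Suppose $S=\emptyset$, so that $Z$ is a complete Ricci-flat manifold. Each short geodesic segment of $Z$ is a limit of segments of $M_i$, and these remain minimizing when extended by lengths tending to infinity. So every geodesic of $Z$ is a line, and $Z=\R^n$ by the splitting theorem, \cite{CG}. Solving the Dirichlet problem with linear boundary values on large balls, we get harmonic charts on $M_i$ converging to the Euclidean ones in $W^{2,p}$. Hence $r_H(x_i)\to\infty$, a contradiction.

Now suppose that $\dist(y_j,S_j)/r_H(y_j)\to\infty$ in a sequence $Z_j$ of such spaces. Let $d_j=\dist(y_j,S_j)/2$, and let $y_j'$ maximize $(d_j-d(y_j,\cdot))/r_H$ on $\overline B(y_j,d_j)$. Rescale so that $r_H(y_j')=1$. Then $r_H\geq1/2$ on balls about $y_j'$ whose radii tend to infinity. A diagonal sequence of approximating manifolds converges to a Ricci-flat limit space with $S=\emptyset$, which we have just excluded.
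\end{proof}

The next lemma is a version of Green's averaging argument for cones.

\begin{lemma}\label{lem_cone}
Let $Z$ be a limit space with a vertex $o$. If $S$ is empty or isometric to a subset of $\R^{n-3}$, then $\Ric=0$ on $\Reg$.
\end{lemma}

\begin{proof}
Let $Y=\nabla\rho$. For a compactly supported vector field $W$, the identity
\[
\int\Ric(Y,W)=\int\left[\dv Y\dv W-\tr(\nabla Y\circ\nabla W)\right]
\]
extends by continuity to metrics and fields of class $W^{1,p}$. By \eqref{hess} it gives $\Ric(Y,\cdot)=0$.

On $S\Reg$ put $t=X\rho$ and $p^2=2\rho-t^2$. By \eqref{hess}, $Xt=1$ and $Xp^2=0$. Let $\chi$ be a smooth cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$, and define
\[
\varphi=\chi(p^2/P^2)\,\chi(t^2/L^2)\,\eta_s,\qquad\eta_s=1-\chi(\dist(\cdot,S)/s),
\]
with $\eta_s=1$ if $S$ is empty. This is a test function. By rotational symmetry about $Y$, the mean of $\varphi^2\,v\otimes v$ over a fiber has the form
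\[
\eta_s^2\left(a(\rho)g+b(\rho)Y\otimes Y\right),
\]
with $a,b$ smooth and $a\geq0$. So the curvature term in $\mathcal Q(\varphi)$ is $\int\Scal\,\eta_s^2a(\rho)\geq0$.

In a fixed ball, the $4s$-neighborhood of $S$ has measure $O(s^3)$. The measure of the directions with $p\leq2P$, at distance $r$ from $o$, is at most $C(P/r)^m$. Therefore, for $L\geq P$,
\[
\limsup_{s\to0}\mathcal Q(\varphi)\leq\frac{C}{L^2}\,\mu\{p\leq2P,\ |t|\leq2L\}\leq\frac{CP^m}{L}.
\]
Given any test function $\Phi$ on $S\Reg$, fix $P$ so large that $\varphi=1$ near the support of $\Phi$ for large $L$ and small $s$. By \eqref{limitineq} and the Cauchy--Schwarz inequality for the form $\mathcal Q$,
\[
\Big(\int\Ric(v,v)\Phi\,d\mu\Big)^2=\mathcal Q(\varphi,\Phi)^2\leq\mathcal Q(\varphi)\mathcal Q(\Phi).
\]
Letting $s\to0$ and then $L\to\infty$, we obtain $\Ric=0$.
\end{proof}

Let $\Theta_*\geq1$ be the infimum of $\Theta(Z)$ over all limit spaces. We call a limit space \emph{critical} if $\Theta(Z)=\Theta_*$.

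Suppose $M_i\to Z$, $y_i\to y$ and $s_i\to0$, with $r_H(y_i)/s_i$ bounded. A subsequence of $(M_i,s_i^{-2}g_i,y_i)$ converges to a limit space $Z'$, which we call a \emph{blow-up}. By Lemma \ref{lem_mono},
\begin{equation}\label{blow}
\Theta_*\leq\Theta(Z')\leq\Theta(y,P)\leq\Theta(Z)\qquad\text{for all }P>0.
\end{equation}
So blow-ups of critical spaces are critical. Taking $s_i=r_H(y_i)$, we also see that in a critical space every point of $S$ is a vertex.

\begin{lemma}\label{lem_crit}
There is a critical space with $S\neq\emptyset$, and $\Theta_*>1$. In every critical space, a minimizing geodesic with endpoints in $S$ lies in $S$, and $S$ is isometric to a closed convex subset of a Euclidean space.
\end{lemma}

\begin{proof}
Take limit spaces $Z_j$ with $\Theta(Z_j)\to\Theta_*$, and scale them down so that $r_H\leq1/j$ at the base point. A diagonal sequence of approximating manifolds converges to a limit space with $x\in S$ and $\Theta(x,\cdot)\leq\Theta_*$. This space is critical.

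Along this sequence, let $y_i$ maximize $(1-d(x_i,\cdot))/r_H$, and let $s_i=r_H(y_i)$. The corresponding blow-up is critical and has $r_H\geq1/2$ everywhere. If $\Theta_*=1$, all its points are vertices, and Lemma \ref{lem_cone} contradicts Lemma \ref{lem_flat}. So $\Theta_*>1$.

Now let $Z$ be critical and let $o,o'\in S$ be distinct. Suppose that a minimizing geodesic between them contains a point $y\in\Reg$, with $d(o,y)=t\,d(o,o')$. The function $f\geq0$ of Lemma \ref{lem_two} vanishes at $y$. In coordinates centered at $y$, with $g(y)=\delta$, we have $\partial^2f=g+\Gamma\,\partial f$ by \eqref{hess}, and $\partial f(0)=0$. Since $\Gamma\in L^p$ for all $p$, Morrey's inequality gives $f=|x|^2/2+o(|x|^2)$.

On the other hand, $f_i$ is smooth on $B(x_i,R_i/4)$ and has a single critical point there. Indeed, a critical point must lie on the minimizing geodesic from $o_i$ to $o_i'$ and divide it in the ratio $t:(1-t)$. So the sets $\{f_i<c\}$ are connected for fixed $c$ and large $i$. Since $f$ is positive on a small sphere about $y$, it follows that the small sublevel sets of $f$ lie inside that sphere. Hence $\vv\{f\leq s^2/2\}=(1+o(1))\omega_ns^n$ as $s\to0$. This contradicts Lemma \ref{lem_two} ii), because $\Theta_*>1$.

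Finally, associate with $o\in S$ the field $\nabla\rho_i$, viewed in $L^2(B(x_i,1))$ with the normalized measure. By Lemma \ref{lem_two} i), distances are preserved in the limit. So every finite subset of $S$, and therefore $S$ itself, embeds isometrically in a Hilbert space. The image is convex because $S$ is geodesic, and finite dimensional because $Z$ is doubling.
\end{proof}

We shall use the following construction in $M_i$. Given ordered points $o_1,o_2,\dots$ close to each other, and weights $\lambda_j\geq0$ of sum one, their \emph{barycenter} is defined recursively: at step $j$ one moves toward $o_j$ by the fraction $\lambda_j/(\lambda_1+\dots+\lambda_j)$ of the minimizing geodesic. Points of weight zero are ignored. The barycenter is continuous in the weights. If at most $N$ weights are positive, its distance from the corresponding points is at most $N$ times their diameter.

Let $D\subset S$ be a Euclidean $k$-disc, centered at $o$. Applying this construction to fine triangulations of $D$, and smoothing, we get smooth maps $\sigma_i:D\to M_i$ which converge uniformly to the inclusion. If $D$ has radius at least one, let $e_1,\dots,e_k\in D$ be an orthonormal basis, write $\rho_a=d(a,\cdot)^2/2$, and set
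\begin{equation}\label{z}
z=(z^1,\dots,z^k),\qquad z^j=\rho_o-\rho_{e_j}+\tfrac12.
\end{equation}
Then $z$ is the identity on $D$. The corresponding maps $z_i$ on $M_i$ are smooth and uniformly Lipschitz on bounded sets.

\begin{lemma}\label{lem_codim}
In every critical space, $\dim S\leq n-3$.
\end{lemma}

\begin{proof}
Otherwise, after recentering and rescaling, $S$ contains a unit disc $D$ of dimension $n-2$, centered at $x$. We define an energy density, and show that its integral near $D$ tends to zero and is also bounded away from zero.

\emph{Upper bound for the energy.} For $v\in SB(x_i,5)$, consider the chord of $B(x_i,10)$ through $v$. Let $U(v)$ be the Hessian of the distance from its initial point. For each $i$ this is bounded and measurable, and the Riccati equation gives
\begin{equation}\label{riccati}
\int\left(\Ric(v,v)+|U|^2\right)\Phi\,d\mu=\int(\tr U)\,X\Phi\,d\mu
\end{equation}
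for all compactly supported Lipschitz $\Phi$. Let $\mathfrak e_i$ be the mean of $|U|^2$ over the fibers. Take $\Phi=\varphi^2$, with $\varphi$ a function on $M_i$. Since $(\tr U)^2\leq m|U|^2$,
\[
\int\mathfrak e_i\varphi^2\leq4\int|\nabla\varphi|^2+R_i^{-1}\int\varphi^2.
\]
The $t$-neighborhood of $D$ has measure $O(t^2)$. So a logarithmic cut-off between the distances $s^2$ and $s$ from $\sigma_i(D)$ has Dirichlet integral at most $C/|\log s|$ for large $i$. Therefore
\begin{equation}\label{small}
\int_{\{\dist(\cdot,\sigma_i(D))\leq t_i\}}\mathfrak e_i\to0\qquad\text{whenever }t_i\to0.
\end{equation}

\emph{A map which decreases the harmonic radius.} By Vitali's lemma and the volume bounds, we can cover $\overline B(x_i,3)$ by finitely many balls $B(y_j,r_H(y_j)/10)$, with multiplicity bounded independently of $i$. Let $\lambda_j$ be a subordinate partition of unity. Let $o_j$ be a minimum point of $r_H$ on $\overline B(y_j,2C_0r_H(y_j))$, with $C_0$ as in Lemma \ref{lem_flat}. Define $G_i(y)$ as the barycenter of the $o_j$ with weights $\lambda_j(y)$. Then $G_i$ is continuous and
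\[
d(G_i(y),y)\leq C_1r_H(y).
\]
For $\eps>0$, and $y\in B(x_i,2)$ with $r_H(y)\leq\eps$, consider the continuous function
\[
E(y)=r_H(y)^{2-n}\int_{B(y,r_H(y)/\eps)}\mathfrak e_i.
\]
We claim that, for some $\eps<1/(2C_1)$ and all $i\geq1/\eps$,
\begin{equation}\label{halve}
E(y)\leq2\eps\quad\Longrightarrow\quad r_H(G_i(y))\leq r_H(y)/2.
\end{equation}
If not, take counterexamples with $\eps\to0$ and blow up at $y$, at the scale $r_H(y)$. We obtain a critical space $Z'$. In the rescaled metrics $U\to0$ in $L^2$ on bounded sets, so the regular part of $Z'$ is Ricci-flat by \eqref{riccati}. By Lemma \ref{lem_flat}, the boundedly many points $o_j$ which enter in $G_i(y)$ converge to singular points of $Z'$. By Lemma \ref{lem_crit}, so does their barycenter. Hence $r_H(G_i(y))/r_H(y)\to0$, a contradiction. We fix $\eps$ as in the claim.

\emph{Lower bound for the energy.} Let $\delta_i=\max_Dr_H\circ\sigma_i$, so that $\delta_i\to0$. For $q\in D$ put $y_0(q)=\sigma_i(q)$ and $y_{l+1}(q)=G_i(y_l(q))$. Stop at the first index $l_2(q)$ for which $E(y_l(q))\geq2\eps$. By \eqref{halve}, the harmonic radius is halved at each step. So the orbit stays within $2C_1\delta_i$ of $\sigma_i(q)$, and $l_2(q)$ is finite because $r_H$ has a positive minimum on $\overline B(x_i,2)$. Let $l_1(q)\leq l_2(q)$ be the first index for which $E(y_l(q))>\eps$, and write $y(q)=y_{l_1(q)}(q)$.

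The function $l_1$ is upper semicontinuous and $l_2$ is lower semicontinuous. By Hahn's insertion theorem there is a continuous function $\tau$ on $D$ with $l_1\leq\tau\leq l_2$. Join consecutive points of the orbit by minimizing geodesics, parametrized on unit intervals, and let $\tilde\sigma_i(q)$ be the point with parameter $\tau(q)$. Then $\tilde\sigma_i$ is continuous, it is $2C_1\delta_i$-close to $\sigma_i$, and
\[
d(\tilde\sigma_i(q),y(q))\leq2C_1r_H(y(q))<r_H(y(q))/\eps.
\]
Thus the balls $B(y(q),r_H(y(q))/\eps)$ cover $\tilde\sigma_i(D)$. Choose a disjoint subfamily, with radii $r_\nu/\eps$, whose five-fold enlargements still cover $\tilde\sigma_i(D)$.

The maps $z_i\circ\tilde\sigma_i$ converge uniformly to the identity of $D$. By degree theory, their images contain the disc of radius $1/2$ for large $i$. Since the $z_i$ are uniformly Lipschitz, $\sum(r_\nu/\eps)^{n-2}\geq c$. The integral of $\mathfrak e_i$ over the disjoint balls is then at least
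\[
\eps\sum r_\nu^{n-2}\geq c\,\eps^{n-1}.
\]
These balls lie within $2\delta_i/\eps$ of $\sigma_i(D)$, and this contradicts \eqref{small}.
\end{proof}

\begin{proof}[Proof (of Proposition \ref{prop_main})]
Among the critical spaces with $S\neq\emptyset$, choose one for which $k=\dim S$ is maximal. Blow up at a relative interior point of $S$, with $s_i\to0$ sufficiently slowly. The singular set of the new critical space $Z$ contains a copy of $\R^k$. By maximality and Lemma \ref{lem_crit} it equals $\R^k$. By Lemmas \ref{lem_codim} and \ref{lem_cone}, $k\leq n-3$ and $\Ric=0$ on $\Reg$. Note that $\vv(S)=0$, so $\Reg$ is dense. Let $o$ be the origin of $S$, and define $z$ by \eqref{z}.

First we show that $\Reg$ is connected. Let $y,y'\in\Reg\cap B(o,L)$, and choose $y_i\to y$ and $y_i'\to y'$. Let $D'\subset D$ be the discs in $S$ centered at $o$, with radii $L+1$ and $L+3$. Given a small $\eps>0$, let $\lambda$ be a smooth cut-off function which equals $1$ on the $\eps$-neighborhood of $\sigma_i(D')$ and is supported in its $2\eps$-neighborhood. For large $i$, the smooth map
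\[
\Pi_i(q)=\exp_q\left(\lambda(q)\exp_q^{-1}\sigma_i(z_i(q))\right),
\]
extended by the identity, moves points by at most $C(L)\eps$. For small $\eps$, it is the identity near $y_i$ and $y_i'$, and these points have no other preimages.

Since $k\leq n-2$, we can join $y_i$ to $y_i'$ in $B(o_i,L)$ by an embedded arc which misses $\sigma_i(D)$ and is transverse to $\Pi_i$. Its preimage is a compact $1$-manifold with boundary $\{y_i,y_i'\}$. It therefore contains an arc from $y_i$ to $y_i'$, and this arc lies in $B(o_i,L+1)$ and avoids the $\eps$-neighborhood of $\sigma_i(D')$. A Hausdorff limit of these arcs is a connected subset of $\Reg$ containing $y$ and $y'$.

Next we identify $\Reg$. By Lemma \ref{lem_two} i), at each point of $\Reg$ the map $a\mapsto\nabla\rho_a$ is an isometric embedding of $S=\R^k$ into the tangent space, and hence it is affine. So the fields $\nabla z^j$ are orthonormal, and they are parallel by \eqref{hess}. Moreover $\rho_a-\rho_o+a\cdot z$ is constant on $\Reg$, hence on $Z$, and its value at $o$ is $|a|^2/2$. Minimizing in $a$ we find
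\[
u:=\tfrac12\dist(\cdot,S)^2=\rho_o-\tfrac12|z|^2.
\]
From \eqref{hess} and $|\nabla\rho_a|^2=2\rho_a$ we get
\[
\Hess u=g-\sum_jdz^j\otimes dz^j,\qquad|\nabla u|^2=2u,\qquad\langle\nabla u,\nabla z^j\rangle=0.
\]
The map $(z,u):\Reg\to\R^k\times(0,\infty)$ is proper. So the flows of $\nabla z^j$ and $\nabla u$ are complete, and they identify $\Reg$ isometrically with
\[
\R^k\times\left((0,\infty)\times N,\ dr^2+r^2g_N\right),\qquad r=\sqrt{2u}.
\]
Here $N$ is closed and connected, of dimension $n-k-1\geq2$. Since $\Ric=0$, we have $\Ric_N=(n-k-2)g_N$. By Bishop's inequality, $N$ has volume at most that of the unit sphere. Using Lemma \ref{lem_two} ii) we conclude that
\[
\Theta_*\,\omega_n=\vv(B(o,1))=\Vol\{|z|^2+r^2<1\}\leq\omega_n,
\]
which contradicts $\Theta_*>1$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{th_local})]
By \eqref{upper}, $\Vol B(y,t)\leq CVt^n$ for $y\in B(x,1/2)$ and $t\leq1/4$. Suppose that $s_i=r_H(x_i)\to0$ along a sequence of manifolds as in the statement. Then $(M_i,s_i^{-2}g_i,x_i)$ is admissible with $\Lambda=CV$, and has harmonic radius one at the base point. This contradicts Proposition \ref{prop_main}. Hence $r_H(x)\geq c(n,V)$.

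Proposition \ref{prop_reg} i) now bounds $g$ in $W^{1,2p}$ on a harmonic chart of definite size. A linear change of coordinates making $g(x)=\delta$, and the restriction to a small enough ball, give the stated inequalities.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{th_main})]
After a fixed rescaling we have $\Scal\geq-1$ and $\inj\geq1$. By the previous proof, $r_H$ is uniformly bounded from below. In view of the volume bound, $M_i$ is covered by a bounded number of harmonic charts of a fixed size. By Proposition \ref{prop_reg} ii), along a subsequence the metrics converge in these charts strongly in every $W^{1,p}$. The transition maps are harmonic, so they subconverge in $C^2$ by the Schauder estimates. The usual patching of charts, \cite{AC,Pet}, gives the manifold $M$ and the diffeomorphisms $F_i$. In particular there is no infinite sequence of pairwise non-diffeomorphic manifolds in the class.
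\end{proof}

\begin{proof}[Proof (of Theorem \ref{th_rigid})]
Suppose that $M$ has no conjugate points. Then its universal covering $\tilde M$ has infinite injectivity radius. The lower limit in \eqref{growth} does not depend on the center. So \eqref{upper} gives a constant $\Lambda$ such that $\Vol B(y,t)\leq\Lambda t^n$ for all $y\in\tilde M$ and $t>0$.

The constant sequence $(\tilde M,o)$ is therefore admissible, and $r_H(o)=+\infty$ by Proposition \ref{prop_main}. Letting $r\to\infty$ in \eqref{chart}, we obtain charts on arbitrarily large balls in which the metric subconverges locally uniformly to a constant one. Hence $\tilde M$ is isometric to $\R^n$, and $M$ is flat.
\end{proof}

\end{document}
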